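\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{THEOREM}
\newtheorem{lem}{LEMMA}
\theoremstyle{definition}
\newtheorem{rem}{REMARK}
\newcommand{\infspec}{\operatorname{inf\,spec}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Em}{\mathcal{E}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Gg}{\mathcal{G}}
\numberwithin{equation}{section}

\begin{document}

\title[Mass renormalization to all orders]{Mass renormalization to all orders for a non-relativistic electron coupled to photons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Pauli--Fierz Hamiltonian of one electron with spin, without dipole approximation or infrared cutoff, for small coupling $\al$ and ultraviolet cutoffs $\la$ as large as $\exp(\al^{-\delta})$. We first show that the self-energy is $2\al\pi^{-1}\la$ to leading order for large $\la$ in this range.

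We then prove that the model is renormalizable to all orders. For every $n$, one choice of the bare mass makes the binding energy in every potential of Coulomb type independent of the cutoff in such a range, up to $O(\al\la^{-\delta}+\al^n)$. Both results concern the exact spectrum and not only formal power series.
\end{abstract}
\maketitle

\section{Introduction and main results}

Non-relativistic quantum electrodynamics needs an ultraviolet cutoff $\la$. Since Kramers and Bethe it has been hoped that $\la$ disappears from observable energies once the bare mass is adjusted. Lieb and Loss \cite{LL} formulated this hope as a mathematical program, and they showed that perturbation theory in $\al$ can be misleading. For a spinless particle it predicts a self-energy of order $\al\la^2$, whereas the true value is at most $C\al^{2/7}\la^{12/7}$. This order is sharp, by \cite{BH} for product states and by \cite{F1} in general. The second coefficient of the spinless effective mass grows like $\sqrt\la$ \cite{HSp}; see \cite{F2} on the breakdown of mass renormalization.

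For the electron with spin, Hainzl \cite{H} computed the self-energy to first order in $\al$ and showed that the field increases the binding energy. Hainzl and Seiringer \cite{HS} found that the first order shift has a finite limit as $\la\to\infty$ after mass renormalization. Higher orders at fixed $\la$ are treated in \cite{CH,BV}. In these works the errors grow like powers of $\la$, or their dependence on $\la$ is not followed. Here we show that, with spin, no power of $\la$ survives in the binding energy at any order, and that the bare mass absorbs all the logarithms.

The results are stated in this section and proved in Sections 3 and 4, after some notation in Section 2. In Section 5 we compute the first coefficient of the bare mass. Two auxiliary proofs are given in the appendix.

\subsection{Self-energy of an electron}
Let $\hbar=c=1$ and let $\mu/2$ be the bare mass. On $L^2(\mathbb R^3;\mathbb C^2)\otimes\mathcal F$, where $\mathcal F$ is the photon Fock space, we consider
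\begin{equation}
T_\mu=\mu^{-1}D^2+H_f,\qquad D=\sigma\cdot(p+\sqrt\al A(x)).
\end{equation}
Here $p=-i\nabla_x$, $H_f=\sum_\lambda\int|k|a^*_\lambda(k)a_\lambda(k)dk$, and
\begin{equation}
A(x)=\sum_{\lambda=1,2}\int\frac{\chi(k)}{2\pi|k|^{1/2}}\,\eps_\lambda(k)\big[a_\lambda(k)e^{ikx}+a^*_\lambda(k)e^{-ikx}\big]dk,
\end{equation}
with transverse polarization vectors $\eps_\lambda$ and $\chi=1_{|k|\le\la}$, $\la\ge1$. For $\mu=1$ this is the operator of \cite{H}. We fix $C_0$ and consider all real potentials with
\begin{equation}\label{pot}
\|V\psi\|\le C_0(\|p\psi\|+\|\psi\|).
\end{equation}
They may depend on $\al$. By Hardy's inequality the Coulomb potential $-Z\al/|x|$ is included. The operator $T_\mu+V$ is self-adjoint on the domain of $p^2+H_f$ \cite{Hi}. The self-energy and the binding energy are
\[
\Sigma(\mu,\la)=\infspec T_\mu,\qquad \Bb(V;\mu,\la)=\Sigma(\mu,\la)-\infspec(T_\mu+V).
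\]
We write $L=\ln(3\la)$.

\begin{thm}\label{t1}
There are $\delta,\al_0,C>0$, depending only on $C_0$, such that for $\al\le\al_0$ and $1\le\la\le\exp(\al^{-\delta})$
\begin{gather*}
\big|\Sigma(1,\la)-2\al\pi^{-1}\la\big|\le CL^C(\al+\al^2\la),\\
\big|\Bb(V;1,\la)+\infspec(p^2+V)\big|\le C\al L^C .
\end{gather*}
\end{thm}

The error in \cite[Theorem 1]{H} contains $\al^2\la^3$, so that theorem identifies the leading term only for $\la\ll\al^{-1/2}$. For large $\la$, the bounds of \cite{LL} are $C^{-1}\al\la\le\Sigma\le C\sqrt\al\la^{3/2}$.

\subsection{Renormalization of the binding energy}
The following is our main result.

\begin{thm}\label{t2}
There are real functions $\mu_1(\la),\mu_2(\la),\dots$, independent of $\al$ and $V$, with $|\mu_j(\la)|\le C_jL^{C_j}$ and
\begin{equation}\label{mu1}
\mu_1(\la)=-\frac{16}{3\pi}\ln\la+O(1),
\end{equation}
which have the following property. Fix $n\ge1$ and put $\mu(\la)=1+\sum_{j=1}^n\al^j\mu_j(\la)$. There are $\delta,\al_0,C>0$, depending only on $n$ and $C_0$, such that
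\begin{equation}\label{main}
\big|\Bb(V;\mu(\la),\la)-\Bb(V;\mu(\la'),\la')\big|\le C\big(\al\la^{-\delta}+\al^n\big)
\end{equation}
for all $\al\le\al_0$, all $1\le\la\le\la'\le\exp(\al^{-\delta})$ and all $V$ satisfying \eqref{pot}.
\end{thm}

In particular, the radiative shift of the hydrogen ground state is independent of the cutoff to every order in $\al$. The proof also shows that each perturbative coefficient of a renormalized resolvent converges in norm as $\la\to\infty$ (Lemma \ref{conv}).

\begin{rem}
We do not treat the limit $\la\to\infty$ at fixed $\al$, and we give no numerical values for $\delta$ and $\al_0$.
\end{rem}

\begin{rem}
In \cite{HI} the $\al^2$ coefficient of the effective mass with spin is reported to grow like $\la^2$. The effective mass is not among the quantities expanded here. We find no divergence of this kind in the resolvent, and we have not traced the discrepancy.
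\end{rem}

The proof keeps the square $D^2$ intact. Written as a first order system, in the manner of L\'evy-Leblond \cite{Le}, the eigenvalue equation has no divergence worse than logarithmic, apart from the self-energy. We establish this by multiscale power counting \cite{W,R} and obtain an approximate dressed electron. Dividing by it turns $T_\mu$ into a small perturbation of the free Hamiltonian, except where the field is large. This step uses correctors and stream matrices as in homogenization theory \cite{JKO}. Large fields are excluded by Agmon-type estimates \cite{A} in field space. Finally, an inclusion--exclusion identity reduces renormalizability to form factors with a wide gap, for which it is a homogenization problem.

\section{Notation}

We put $g=\sqrt\al$. In the proofs $\chi$ may be any real radial function with $|\chi|\le1_{|k|\le\la}$. Repeated indices are summed.

We realize $\mathcal F$ as $L^2$ of a Gaussian measure $\mathbb P$, with expectation $\Ex$, so that $A(x)$ is a multiplication operator. Vectors with at most $j$ photons are the polynomials of degree $\le j$. The annihilation operator is the gradient $\partial$, with values in the one-photon space. With $\omega=|k|$ we set
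\[
\nabla=\omega^{1/2}\partial,\qquad H_f=\nabla^*\nabla .
\]
Thus $\nabla$ always acts on the field. On the form domain $\Hh^1$ of $p^2+H_f$ we use the norms
\[
\|\phi\|_K^2=K^{-1}\|p\phi\|^2+\|\nabla\phi\|^2+K\|\phi\|^2 .
\]
The default is $K=1$, and $\Hh^{-1}$ is the dual space. If $A_<$ is the part of $A$ with $|k|<K$, then
\begin{equation}\label{soft}
\|A_<\phi\|\le CK^{1/2}\|\phi\|_K .
\end{equation}

By Nelson's hypercontractivity (see \cite[Ch.~5]{J}), a Hilbert space valued polynomial $F$ of degree $\le j$ satisfies
\begin{equation}\label{hyp}
\|F\|_{L^s}\le(s-1)^{j/2}\|F\|\quad(s\ge2),\qquad
\big\||F||\phi|\big\|\le3(2N+1)^{j/2}\|F\|\|\phi\| .
\end{equation}
The second bound follows from the first and H\"older's inequality. It holds if $\phi$ has degree $\le N$ in the modes on which $F$ depends.

A field $F(x)$ is \emph{stationary} if it is the translate of $F(0)$ by $x$. We then put $\|F\|^2=\Ex|F(0)|^2$. On stationary fields $p$ and $H_f$ multiply the $j$-photon kernel by $q=-\sum k_i$ and $\Om=\sum|k_i|$, so $|q|\le\Om$. For matrix fields, $F^*$ is the pointwise adjoint.

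Formal power series in $g$ are computed modulo $g^{N+1}$, with $N\ge2$. Put $\Ll=NL$. For $X=\sum g^jX_j$ we write
\[
X\prec b\qquad\text{if}\qquad\|X_j\|\le C\Ll^{Cj}b\quad\text{for all }j,
\]
where $C$ is independent of $N,\la,\chi$ and of the parameters $K,\nu$ below. Throughout, $\mu$ is a real polynomial in $g^2$ with constant term $1$ and $\mu\prec1$. Constants may depend on the constant in this bound.

Let $\Pi$ be the projection onto states without photons of momentum $|k|\ge1$. We call $V$ \emph{admissible} if it satisfies \eqref{pot} and $p^2+V\ge-\frac14$. In that case
\begin{equation}\label{h0}
H_0=p^2+H_f+V+\Pi\ge\tfrac34,\qquad H_0\ge C^{-1}(p^2+H_f+1).
\end{equation}
We enlarge $C_0$ when necessary to allow bounded constants to be added to $V$. Our basic object, an operator on $\operatorname{Ran}\Pi$, is
\begin{equation}\label{defR}
R(V)=\Pi\big[z(T_\mu-\Em+V)+\Pi\big]^{-1}\Pi ,
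\end{equation}
where $z$ and $\Em$ are parameters.

\section{Proof of Theorem \ref{t1}}

\subsection{The dressed electron}
The next lemma is proved in the appendix. For $\nu=0$ it provides a formal eigenfunction $U$ of $T_\mu$ with total momentum zero. The parameter $\nu$ regularizes small electron momenta.

\begin{lem}\label{dress}
Let $1\le K\le2\la$, $|\nu|\le K$ and $b=\max(|\nu|,\sqrt K)$, and let $\chi$ vanish for $|k|<K$. There are formal series $E=E(\chi,\nu)\in\mathbb R$, a constant matrix $c$, and stationary $2\times2$ matrix fields $U=1+O(g)$, $W=O(g)$ such that
\begin{equation}\label{sys}
(H_f-E)U+(D-i\nu)W=0,\quad (D+i\nu)U-\mu W=c,\quad \Ex U=1,\quad\Ex W=0 .
\end{equation}
The $j$-th coefficients have degree $\le j$, and the following bounds hold.

{\rm(i)} $c\prec|\nu|$ and $\partial_\nu E\prec1$.

{\rm(ii)} Let $F$ be a fixed expression formed from $U$, $U^*$ and constant matrices by taking products and applying matrix functions of $(q,\Om)$ of norm $\le1$. Then
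\[
F\prec1,\qquad \Om^{1/2}(|q|+b)^{-1/2}F\prec1 .
\]

{\rm(iii)} If $F=U^*mW$ with a constant matrix $m$, $|m|\le1$, then $(\Om+b)^{-1/2}F\prec b^{-1/2}$.
\end{lem}

The series are determined order by order, so they are covariant under rotations, and $E=O(g^2)$ is even in $g$. For $\nu=0$, $U$ is even and $W$ is odd under parity, so that $\Ex U^*mW=0$. Put
\[
J_j=U^*\sigma_jW+W^*\sigma_jU,\qquad j=1,2,3 .
\]

Let $\chi$ and $\chi'$ vanish for $|k|<K$ and agree for $|k|>K'\ge K$. Interpolate linearly between them, differentiate \eqref{sys}, and pair the result with $(U,W)$. This gives $\dot E\,\Ex U^*U=g\,\Ex\dot A_jJ_j$. Since $\|(\Om+b)^{1/2}\dot A\|\le CK'^{3/2}$, part (iii) yields
\begin{equation}\label{FH}
E(\chi,\nu)-E(\chi',\nu)\prec K'^{3/2}b^{-1/2}.
\end{equation}
For general $\chi$ and $K=1,2,4,\dots$ define
\[
E_K=E(\chi1_{|k|\ge K},K),\qquad E_*=E(\chi1_{|k|\ge1},0).
\]
By (i) and \eqref{FH}, $E_K-E_{2K}\prec K$ and $E_*-E_1\prec1$. As $E_K=0$ for $K>\la$, we obtain
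\begin{equation}\label{EK}
E_*-E_K\prec K,\qquad E_*\prec\la .
\end{equation}

We now divide by $U$. Split $A=A_<+A_>$ at $|k|=K$, and put $D_>=\sigma\cdot(p+gA_>)$, $\pi_j=p_j+gA_{<,j}$ and $\pi_0=1$. Let $E$ be real, and let $U,W$ be any stationary polynomial fields in the modes $K\le|k|\le\la$. Define $J_1,J_2,J_3$ as above and
\begin{gather*}
r=D_>U-\mu W,\qquad J_0=W^*r+U^*\big((H_f-E)U+D_>W\big),\\
\Dd=\sigma_jU\pi_j,\qquad Z_a=\nabla\Om^{-1}(J_a-\Ex J_a)\quad(a=0,\dots,3),\\
I=U^*\nabla U-(\nabla U^*)U,\qquad \tilde I=(\Om+\omega)^{-1}I,\qquad
\Xi_{lm}=\nabla_m\tilde I_l-\nabla_l\tilde I_m .
\end{gather*}
Here $l,m$ refer to a real orthonormal basis of the one-photon space.

\begin{lem}\label{ident}
With these definitions,
\begin{multline}\label{id}
\big(U\phi,(T_\mu-E)U\phi\big)=\mu^{-1}\|(\Dd+r)\phi\|^2+\|U\nabla\phi\|^2+(\nabla\phi,\Xi\nabla\phi)\\
+\sum_{a=0}^3\Big[2\Re(\nabla\phi,Z_a\pi_a\phi)+\big(\phi,(\Ex J_a)\pi_a\phi\big)\Big].
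\end{multline}
\end{lem}

\begin{proof}
As operators, $DU=\Dd+r+\mu W$. The Leibniz rule therefore gives
\[
U^*(T_\mu-E)U=\mu^{-1}(\Dd+r)^*(\Dd+r)+\nabla^*U^*U\nabla+\mathcal C,\qquad
\mathcal C=J_a\pi_a-I\cdot\nabla .
\]
In particular $\mathcal C$ is symmetric. Hence $J_0-J_0^*$ is a divergence, and $\Ex J_0$ is Hermitian.

We have $\nabla^*Z_a=J_a-\Ex J_a$ and $Z_a\cdot\nabla A_<=0$. Consequently
\[
(\Ex J_a)\pi_a+\nabla^*Z_a\pi_a+\pi_aZ_a^*\cdot\nabla
=J_a\pi_a+\big[Z_0^*-Z_0+(p_jZ_j)\big]\cdot\nabla .
\]
The left side is symmetric and the bracket is a gradient. Subtracting this operator from $\mathcal C$ leaves a symmetric operator $Y\cdot\nabla$, where $Y+I$ is a gradient. Its symmetry forces $\nabla^*Y=0$.

Put $\tilde Y=(\Om+\omega)^{-1}Y$. Then $\nabla^*\tilde Y=0$, and $[\nabla_m,\nabla_l^*]=\omega_{ml}$ gives
\[
Y_m=\nabla_l^*(\nabla_l\tilde Y_m-\nabla_m\tilde Y_l).
\]
Since $(\Om+\omega)^{-1}\nabla=\nabla\Om^{-1}$, gradients do not contribute to the antisymmetric tensor on the right, which thus equals $\Xi_{lm}$. So $Y\cdot\nabla=\nabla_l^*\Xi_{lm}\nabla_m$.
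\end{proof}

The computation is made for smooth $\phi$. By approximation it extends to $\phi\in\Hh^1$ of bounded degree in the modes $|k|\ge K$. It also extends to $\phi\in\Hh^1$ multiplied by a Lipschitz cutoff on whose support the coefficients and their derivatives are bounded.

For the fields of Lemma \ref{dress} we have $r=c-i\nu U$ and $J_0=W^*r+i\nu U^*W$. Moreover $\|Z_a\|=\|\Om^{-1/2}(J_a-\Ex J_a)\|$ and $\|\Xi\|\le\|\omega^{-1/2}I\|$. Part (iii) holds also with $U^*$ replaced by $1$, as its proof shows. Together with \eqref{hyp} this gives, for $j=1,2,3$,
\begin{equation}\label{coef}
U-1,\ \Xi,\ \Ex J_j\prec1,\qquad r,\ \Ex J_0\prec|\nu|,\qquad Z_j\prec b^{-1/2},\qquad Z_0\prec|\nu|b^{-1/2}.
\end{equation}
All these series vanish at $g=0$.

\subsection{Lower bound}
We now let $g$ be a number and assume
\begin{equation}\label{regime}
N=N_0+\lceil L\rceil,\qquad L\le g^{-\delta},\qquad g\le g_0 ,
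\end{equation}
with $N_0\ge2$ fixed and $\delta,g_0$ sufficiently small. We truncate $U,W,E$ at order $N$ and use the resulting polynomials in Lemma \ref{ident}. The bounds \eqref{coef} then persist for $\nu=K$. Indeed, the coefficients of order $j>N$ are at most $\la^C\Ll^{Cj}$, and $\la\le e^j$ for such $j$.

\begin{lem}\label{stab}
Under \eqref{regime}, $T_\mu-E_*+V+\Pi\ge\frac23$ for admissible $V$.
\end{lem}

\begin{proof}
Put $\eps=g^{1/4}$ and $M=g^{-1/2}$.

\emph{Small fields.} For dyadic $K\le2\la$ use the fields belonging to $\chi1_{|k|\ge K}$ and $\nu=K$. Set
\begin{gather*}
F=(U-1,\ \Xi,\ K^{-1}r,\ K^{1/2}Z_j,\ K^{-1/2}Z_0),\\
\Gamma_K^2=\sum_{l,m\ge0}(C_1N\la)^{-2m}|\nabla_x^m\partial^lF|^2 .
\end{gather*}
The frequencies of $F$ are $O(N\la)$, so the sum converges for large $C_1$. By construction $|\partial\Gamma_K|\le\Gamma_K$ and $|\nabla_x\Gamma_K|\le C_1N\la\Gamma_K$. From \eqref{coef} and \eqref{hyp},
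\[
\|\Gamma_K(x)\|_{L^{1/g}}\le C\sum_{j\ge1}(g^{1/2}\Ll^C)^j\le g^{1/3}.
\]
Hence $\mathbb P(\Gamma_K(x)>\eps/3)\le e^{-1/g}$. A union bound over a net of mesh $(C_1N\la)^{-1}$ gives, for every $y\in\mathbb R^3$,
\begin{equation}\label{rare}
\mathbb P\big(\Gamma_K(x)>\eps\text{ for some }|x-y|\le e^M\big)\le e^{-2M}.
\end{equation}

Let $\theta_K$ be the function of $\Gamma_K$ which is $1$ up to $\eps$, $0$ from $2\eps$ on, and linear in between. Both $\nabla\theta_K$ and $\nabla_x\theta_K$ are bounded by $(\la/g)^C1_{\Gamma_K>\eps}$.

Suppose that $\phi$ contains the factor $\theta_K$. In \eqref{id} lower the coefficient $\mu^{-1}$ of the first square to $1/(2K)$. By \eqref{soft},
\[
\big(U\phi,(T_\mu-E_K)U\phi\big)\ge\frac1{2K}\|p\phi\|^2+\|\nabla\phi\|^2-C\eps\|\phi\|_K^2 .
\]
Also $|(U\phi,VU\phi)|\le\frac1{4K}\|p\phi\|^2+CK\|\phi\|^2$, and $|E_K-E_*|\le K$ by \eqref{EK}. Thus
\begin{equation}\label{scale}
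\big(U\phi,(T_\mu+V-E_*-1)U\phi\big)\ge\tfrac12\|\nabla\phi\|^2-CK\|\phi\|^2 .
\end{equation}

\emph{Large fields.} Let $\lambda=\infspec(T_\mu+V+\Pi)$. We may assume $\lambda\le E_*+1$. Choose a unit vector $\Psi$ with $\|(T_\mu+V+\Pi-\lambda)\Psi\|\le e^{-M}$, and put $w_K=\|1_{\Gamma_K>\eps}\Psi\|^2$. We claim that for $K\ge2$
\begin{equation}\label{rec}
w_{K/2}\le(\la/g)^C\big(w_K+e^{-M/4}\big).
\end{equation}

Let $B_y$ be the event in \eqref{rare} for $K/2$, and let $h_y=(H_f+1)^{-1}1_{B_y}+e^{-2M}$. Choose a smooth $\zeta_y(x)=\zeta(x-y)$, supported in $|x-y|\le e^M$, with $\int\zeta^2=1$ and $\int|\nabla_x\zeta|^2\le Ce^{-2M}$. Put
\[
\Theta_y=\theta_K\zeta_yh_y^{1/8},\qquad\phi_y=U^{-1}\Theta_y\Psi .
\]
For $H=T_\mu+V-\lambda$ and real $\Theta$ we have the localization formula
\begin{equation}\label{ims}
(\Theta\Psi,H\Theta\Psi)=\Re(\Theta^2\Psi,H\Psi)+\big(\Psi,(\mu^{-1}|\nabla_x\Theta|^2+|\nabla\Theta|^2)\Psi\big).
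\end{equation}
Here $H\Psi=-\Pi\Psi+O(e^{-M})$. Since $h_y$ and $\Pi\Psi$ depend on disjoint sets of modes,
\[
\int|(\Theta_y^2\Psi,\Pi\Psi)|dy\le\sup_y\|h_y^{1/4}\|\le Ce^{-M/2}.
\]
Let $\eta$ denote quantities bounded by the right side of \eqref{rec}. Integrating \eqref{ims} over $y$ and using \eqref{scale}, we find
\[
\int\big(\tfrac12\|\nabla\phi_y\|^2-CK\|\phi_y\|^2\big)dy\le\tfrac1{16}\int\big\||\nabla\ln h_y|\phi_y\big\|^2dy+\eta .
\]
By Lemma \ref{gauss}(a) in the appendix, this implies
\[
\int\|\nabla\phi_y\|^2dy\le CK\int\|\phi_y\|^2dy+\eta .
\]
By Lemma \ref{gauss}(b),
\[
\int\|\phi_y\|^2dy\le Ce^{-M/4}+\frac C{MK}\int\|\nabla\phi_y\|^2dy .
\]
Since $M$ is large, both integrals are bounded by $\eta$. A second use of Lemma \ref{gauss}(a) gives $\int\|1_{B_y}\theta_K\zeta_y\Psi\|^2dy\le\eta$. This proves \eqref{rec}, because $\int1_{B_y}\zeta_y^2dy\ge1_{\Gamma_{K/2}>\eps}$.

\emph{Conclusion.} For $K>\la$ we have $\Gamma_K=0$ and $w_K=0$. After $O(L)$ steps,
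\[
w_1\le(\la/g)^{CL}e^{-M/4}\le e^{-M/5}.
\]
Write $\theta_1\Psi=U\phi$. Then $\|\phi\|=1+O(\eps)$, and \eqref{ims} shows that $(U\phi,(H+\Pi)U\phi)=O(\eps)$. On the other hand, \eqref{id} with $K=1$ gives
\[
\big(U\phi,(T_\mu-E_1+V+\Pi)U\phi\big)\ge(\phi,H_0\phi)-C\eps\|\phi\|_1^2 .
\]
By \eqref{h0} and \eqref{EK}, $\lambda\ge E_*+\frac34-C\eps$.
\end{proof}

\subsection{Expansion of the resolvent}
In \eqref{defR} we write $\Em=E_*+d$. We assume that $z$ and $d$ are real polynomials in $g^2$ with constant terms $1$ and $0$, and that $z,d\prec1$. Let $\sum g^jR_j(V)$ be the formal Neumann series of $R(V)$ about $H_0$.

\begin{lem}\label{exp}
For admissible $V$ we have $\|R_j(V)\|\le C\Ll^{Cj}$ for $j\le N$. Under \eqref{regime} the operator inverted in \eqref{defR} is $\ge\frac12$, and for $m\le N_0$
\begin{equation}\label{rem}
\Big\|R(V)-\sum_{j\le m}g^jR_j(V)\Big\|\le C(g\Ll^C)^{m+1}.
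\end{equation}
\end{lem}

\begin{proof}
Use $U$ with $K=1$ and $\nu=0$. By \eqref{id}, as formal series,
\[
U^*\big[z(T_\mu-\Em+V)+\Pi\big]U=H_0+\sum_{j\ge1}g^jP_j .
\]
The operator $P_j$ raises the degree in the modes $|k|\ge1$ by at most $j$, and $H_0$ preserves that degree. By \eqref{coef} and \eqref{hyp}, $P_j$ maps vectors of degree $\le N$ from $\Hh^1$ to $\Hh^{-1}$ with norm $\le\Ll^{Cj}$.

Let $f\in\operatorname{Ran}\Pi$ be a unit vector. Then $\phi=(H_0+\sum g^jP_j)^{-1}U^*f\prec1$ in $\Hh^1$. The series $\Psi=U\phi$ solves $[z(T_\mu-\Em+V)+\Pi]\Psi=f$. It is $\prec1$ in $L^2$, which proves the first claim, and it is $\prec\la$ in $\Hh^1$.

Truncated at order $N$, $\Psi$ solves the equation up to an error $\la^C(g\Ll^C)^{N+1}$ in $\Hh^{-1}$. By Lemma \ref{stab} the operator is $\ge\frac12$. By \eqref{soft} it is then also $\ge C^{-1}\la^{-C}(p^2+H_f+1)$. Since $\la\le e^N$, \eqref{rem} follows.
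\end{proof}

The resolvent determines the ground state energy as follows. Normalize $V$ by $\infspec(p^2+V)=0$, so that $V-t$ is admissible for $|t|\le\frac14$. Put $\varrho(t)=\|R(V-t)\|^{-1}$. By \eqref{rem}, $\varrho(t)=1-t+O(g\Ll^C)$. For unit vectors $f$,
\[
\frac d{dt}(f,R(V-t)f)\ge z(f,R(V-t)f)^2 ,
\]
so $\varrho(t)+zt$ is non-increasing. By the Birman--Schwinger principle, $T_\mu-\Em+V\ge t$ if and only if $\varrho(t)\ge1$. Hence $t_V=\infspec(T_\mu+V)-\Em$ is the solution of $\varrho(t)=1$. For two choices of form factor and parameters we conclude that
\begin{equation}\label{BS}
|t_V-t_V'|\le C\sup_{|t|\le1/4}\|R(V-t)-R'(V-t)\| .
\end{equation}

To finish the proof of Theorem \ref{t1}, take $z=\mu=1$ and $d=0$, and compare the cutoffs $\la$ and $1$. The coefficients $R_0$ and $R_1$ are the same for both, because a photon with $|k|\ge1$ has to be emitted and absorbed. For the cutoff $1$ we have $E_*=0$ and $t_V=O(\al)$. The upper bound comes from the vacuum. The lower bound comes from $T_1\ge(1-C\al)p^2-C\al$, a consequence of Schwarz' inequality. Thus \eqref{rem} and \eqref{BS} give
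\[
\infspec(T_1+V)=E_*+\infspec(p^2+V)+O(\al L^C).
\]
Finally, \eqref{sys} to second order and \eqref{EK} give
\[
E_*=\frac{2\al}\pi\int_1^\la\frac{k\,dk}{1+k}+O(\al^2L^C\la).
\]
This proves the theorem. \qed

\section{Proof of Theorem \ref{t2}}

Until the last paragraph of this section all series are formal. The order $N$ is fixed, and constants may depend on it.

\subsection{Choice of the parameters}
Fix non-zero vectors $f_1,f_2$ without photons, with electron momenta in $|p|<1$ and $1<|p|<2$, respectively. We require that
\begin{equation}\label{cond}
(f_1,R(0)f_1),\qquad(f_2,R(0)f_2),\qquad(f_1,R(1)f_1)
\end{equation}
be independent of $g$. Here $0$ and $1$ are constant potentials.

The coefficients $\hat z,\hat d,\hat\mu$ of $g^j$ enter $R_j(V)$ only through the term
\[
-R_0\big[(\hat z-\hat\mu)p^2+\hat z(H_f+V)-\hat d\,\big]R_0 .
\]
The resulting linear map from $(\hat z,\hat d,\hat\mu)$ to \eqref{cond} is invertible. Indeed, if the first two numbers vanish, then $\hat z=\hat\mu$ and $\hat d=0$, and the third then gives $\hat z=0$.

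So \eqref{cond} determines real series $z,\Em,\mu$ in $g^2$. By Lemma \ref{exp} and induction on the order, $z,d,\mu\prec1$. We write $R^\chi(V)$ for the series \eqref{defR} with these parameters. For $\chi=1_{|k|\le\la}$, we define $\mu_j(\la)$ as the coefficient of $g^{2j}$ in $\mu$.

Since $g$ and $\chi$ occur only as $g\chi$, the coefficient $R_j^\chi(V)$ is a homogeneous polynomial of degree $j$ in $\chi$.

\subsection{Form factors with a gap}

\begin{lem}\label{gap}
Let $\chi=\chi_0+\chi_1$, with $\chi_0$ supported in $|k|\le K_0$ and $\chi_1$ in $K\le|k|\le\la$, where $1\le K_0\le K$. For admissible $V$ and $j\le N$,
\[
\|R_j^\chi(V)-R_j^{\chi_0}(V)\|\le C(LK_0)^CK^{-1/6}.
\]
\end{lem}

\begin{proof}
Call a series \emph{tame} if its coefficients are at most $C(LK_0)^C$, and \emph{small} if it is $K^{-1/6}$ times a tame series. Let $z,\Em,\mu$ be the parameters for $\chi$. Take $U,W$ from Lemma \ref{dress} for $\chi_1$ and $\nu=0$, so that $b=\sqrt K$. By \eqref{FH}, $\Em'=\Em-E(\chi_1,0)$ is tame.

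In \eqref{id} we now have $r=J_0=\Ex J_j=0$, and $Z_j\prec K^{-1/4}$. Up to small terms, the form of $U^*[z(T_\mu-\Em+V)+\Pi]U$ is therefore
\begin{multline}\label{form}
z\Big[\mu^{-1}(\Dd\phi',\Dd\phi)+\big(\nabla\phi',(U^*U+\Xi)\nabla\phi\big)+\big(\phi',(V-\Em')U^*U\phi\big)\Big]\\
+(\Pi U\phi',\Pi U\phi).
\end{multline}
As in Lemma \ref{exp}, its inverse is tame from $\Hh^{-1}$ to $\Hh^1$ on vectors of bounded degree in the modes $|k|\ge K$. It thus suffices to construct an approximate solution.

\emph{The cell problem.} Let $\mathcal R_l=q_l(\sigma\cdot q)^{-1}$ on the complement of the vacuum, and let $\mathcal R_l=0$ on the vacuum. Consider the equation
\[
\sigma_lU\mathcal R_lX_j+U\,\Ex X_j=-\sigma_jU
\]
for a stationary matrix field $X_j$. At $g=0$ the left side is $X_j$. So the equation is solved by a Neumann series, to whose terms Lemma \ref{dress}(ii) applies. By rotation invariance there are scalar series $v,u,\rho=1+O(g)$ with
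\[
\Ex X_j=-v\sigma_j,\qquad\Ex U^*\sigma_jU=u\sigma_j,\qquad\Ex U^*U=\rho .
\]

Put $Y_j=(\sigma\cdot q)^{-1}1_{|q|>\Om^{2/3}}X_j$. Away from the vacuum $\Om\ge K$. Hence $Y_j$ and $\nabla Y_j$ are small, and $qY_j$ is tame. Where $|q|\le\Om^{2/3}$ and $\Om\ge K$, we have $\Om/(|q|+b)\ge\frac12K^{1/3}$. By Lemma \ref{dress}(ii) the corresponding part of $X_j$ is small. Therefore
\begin{equation}\label{cell}
\sigma_jU+\sigma_lU(q_lY_j)=vU\sigma_j+\text{small}.
\end{equation}

\emph{The approximate solution.} Put $z'=z\rho$ and $\mu'=\mu\rho/(uv)$. For a unit vector $f\in\operatorname{Ran}\Pi$, let $\psi$ be the formal solution of
\begin{equation}\label{low}
\big[z'\big((\sigma\cdot\pi)^2/\mu'+H_f-\Em'+V\big)+\Pi\big]\psi=f .
\end{equation}
This is the equation for the form factor $\chi_0$, so $\psi$ does not depend on the modes $|k|\ge K$. The series $(p^2+H_f+1)\psi$ is tame, because the perturbations of $H_0$ in \eqref{low} are operator bounded with tame bounds.

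Insert $\phi=\psi+Y_j\pi_j\psi$ into \eqref{form}, with any $\phi'$ of norm $\|\phi'\|_1\le1$. Both $\phi-\psi$ and $\nabla(\phi-\psi)$ are small. By \eqref{cell},
\[
\Dd\phi=vU\sigma\cdot\pi\psi+\text{small}.
\]

Let $F$ be a stationary field in the modes $|k|\ge K$, and let $\xi$ be independent of these modes. Then
\begin{equation}\label{avg}
|(\phi',(F-\Ex F)\xi)|\le\|\nabla\phi'\|\,\|\Om^{-1/2}(F-\Ex F)\|\,\|\xi\| .
\end{equation}
So we may replace $U^*$, $U^*U$ and $U^*\sigma_jU$ by their means at a small cost. By \eqref{sys},
\begin{equation}\label{div}
q_j(U^*\sigma_jU)=\mu(U^*W-W^*U).
\end{equation}
This field has mean zero, and by Lemma \ref{dress}(iii) its contribution in \eqref{avg} is small as well. Integration by parts now gives
\[
(\Dd\phi',\Dd\phi)=uv\big(\phi',(\sigma\cdot\pi)^2\psi\big)+\text{small}.
\]

The gradient $\nabla\psi$ has no components with $|k|\ge K$. Hence $\Xi\nabla\psi=0$ and $(\nabla\phi',U^*U\nabla\psi)=(\phi',U^*UH_f\psi)$. Also $\Pi U\psi=\Pi\psi$. By \eqref{avg} and \eqref{low}, the form \eqref{form} thus equals $(\phi',f)$, and hence $(U\phi',f)$, up to a small error. It follows that $R^\chi(V)f=\Pi\psi+\text{small}$.

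\emph{Matching.} We have shown that $R^\chi(V)$ differs by a small series from the series \eqref{defR} for $\chi_0$ with parameters $z',\Em',\mu'$. These parameters are tame and independent of $V$. They therefore satisfy the conditions \eqref{cond} up to small errors. By induction on the order, they differ from the parameters of $R^{\chi_0}$ by small series. This proves the lemma.
\end{proof}

\subsection{Removal of the gap}

\begin{lem}\label{conv}
There is $\delta=\delta(N)>0$ such that for $\chi=1_{|k|\le\la}$, $\chi'=1_{|k|\le\la'}$, $\la\le\la'<\infty$, admissible $V$ and $j\le N$,
\[
\|R_j^\chi(V)-R_j^{\chi'}(V)\|\le C\la^{-\delta}.
\]
\end{lem}

\begin{proof}
By dyadic summation we may assume $\la'\le2\la$. Let $\beta=1/(12C)$, with $C\ge1$ from Lemma \ref{gap}. Consider the $N+1$ disjoint shells
\[
\la^{\beta^{a+1}}<|k|<\la^{\beta^a},\qquad a=0,\dots,N .
\]
For $S\subset\{0,\dots,N\}$, let $\chi_S$ be $\chi$ with the shells in $S$ removed.

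If we multiply $\chi$ by a variable $s_a$ on the $a$-th shell, $R_j^\chi$ becomes a polynomial of degree $\le N$ in $N+1$ variables. No monomial contains all of them, so
\[
\sum_S(-1)^{|S|}R_j^{\chi_S}(V)=0 .
\]
The same identity holds for $\chi'$.

For non-empty $S$ pick $a\in S$, and put $K=\la^{\beta^a}$ and $K_0=K^\beta$. Then $\chi_S$ and $\chi'_S$ both vanish between $K_0$ and $K$, and they agree below $K_0$. By Lemma \ref{gap},
\[
\|R_j^{\chi_S}(V)-R_j^{\chi_S'}(V)\|\le CL^CK^{-1/12}\le CL^C\la^{-\beta^N/12}.
\]
Subtracting the two identities gives the same bound for $S=\emptyset$.
\end{proof}

We can now prove \eqref{main}. For each of the cutoffs $\la,\la'$, truncate $z,d,\mu$ after the order $g^{2n}$. Apply Lemma \ref{exp} with $N_0=m=2n$, and with $N$ as in \eqref{regime}. For small $\delta$ the remainder in \eqref{rem} is at most $Cg^{2n}$. The coefficients $R_0,R_1$ do not depend on the cutoff, and Lemma \ref{conv} compares the others. Hence the exact operators \eqref{defR} differ by at most $C(\al\la^{-\delta}+\al^n)$, uniformly in admissible $V$.

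For normalized $V$ the binding energy is $t_0-t_V$, and adding a constant to $V$ does not change the left side of \eqref{main}. So \eqref{main} follows from \eqref{BS}. \qed

\section{Computation of the first coefficient}

It remains to verify \eqref{mu1}. The coefficient of $g^2$ in $\mu$ is linear in $\chi^2$, so we compute it for one shell $K\le|k|\le2K$. We use the proof of Lemma \ref{gap} with $\chi_0=0$ and $K_0=1$.

The matching step shows that $\mu'-1$ is small. Multiply \eqref{cell} by $U^*$ and take the expectation. By \eqref{div}, $u-v\rho$ is small. Thus $\mu=u^2/\rho^2$ up to a small series.

From \eqref{sys}, $U=1-g\sigma\cdot\vartheta+O(g^2)$ with $\vartheta=(q^2+\Om)^{-1}\operatorname{curl}A$. This is an isotropic Gaussian vector with
\[
\ell=\Ex|\vartheta|^2=\frac2\pi\int_K^{2K}\frac{k\,dk}{(1+k)^2}.
\]
To second order, $\rho=1+\al\ell$ and $u=1-\frac13\al\ell$. The shell therefore contributes
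\[
-\tfrac83\ell+O(K^{-1/7})=-\frac{16}{3\pi}\ln2+O(K^{-1/7})
\]
to $\mu_1$. Summing over the shells gives \eqref{mu1}, in agreement with the first order result of \cite{HS}.

\appendix
\section{Auxiliary Lemmas}

\begin{proof}[Proof of Lemma \ref{dress}]
\emph{Step 1: graphs.} Put $\Phi=(U,W)^T$ and $\gamma_j=\left(\begin{smallmatrix}0&\sigma_j\\\sigma_j&0\end{smallmatrix}\right)$. Then \eqref{sys} reads
\[
\big(\mathbf t+g\gamma\cdot A-\operatorname{diag}(E,\mu-1)\big)\Phi=(0,c)^T,
\]
where, with $\bar q^2=q^2+\nu^2+\Om$,
\[
\mathbf t=\begin{pmatrix}\Om&\sigma\cdot q-i\nu\\\sigma\cdot q+i\nu&-1\end{pmatrix},\qquad
\mathbf t^{-1}=\frac1{\bar q^2}\begin{pmatrix}1&\sigma\cdot q-i\nu\\\sigma\cdot q+i\nu&-\Om\end{pmatrix}.
\]
We solve this on the complement of the vacuum by iteration, starting from $(1,0)^T$.

By Wick's theorem $\Phi$ is a sum of graphs, each an oriented line of vertices. A vertex emits or absorbs a photon, or is the counterterm $\operatorname{diag}(E,\mu-1)$. It is followed by an edge with the factor $\mathbf t^{-1}(q_i,\Om_i)$, where $q_i,\Om_i$ are determined by the photons present. We say that these photons \emph{cover} the edge. Every edge of the line is covered.

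An \emph{insertion} is a run of consecutive vertices whose photons are all contracted among themselves. Let $S(p,\Om)$ be the sum of the irreducible insertions into an edge with momentum $p$ and energy $\Om\ge|p|$, including the counterterm. Its sign is such that summing all insertions turns $\mathbf t^{-1}$ into $\Gg=(\mathbf t-S)^{-1}$. Then $\Phi$ is the sum of the graphs without insertions, with $\Gg$ on the edges.

The matrix $S$ is Hermitian, and $S_{11}(0,0)$ is a scalar by rotation invariance. The vacuum component of the equation is
\begin{equation}\label{vac}
S_{11}(0,0)=0,\qquad c=i\nu-S_{21}(0,0).
\end{equation}
It determines $E$ and $c$ order by order.

We measure series by $|X|_\tau=\sum_{j\le N}\tau^j|X_j|$, where $\tau=\Ll^{-C_2}$ with $C_2$ large. We shall show that, block by block,
\begin{equation}\label{prop}
|\Gg(q,\Om)|_\tau\le\frac2{\bar q^2}\begin{pmatrix}1&\bar q\\\bar q&\Om\end{pmatrix}\qquad(\Om\ge K,\ \Om\ge|q|).
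\end{equation}
The terms up to order $j$ are needed, and estimated, only for $\Om\le(N+1-j)\la$. In Steps 2 and 3 we assume \eqref{prop}.

Call a vertex together with the following edge a \emph{step}. Each step has a factor $C/\bar q_i$. An \emph{up step}, which changes the block index from 1 to 2, has the additional factor $\Om_i/\bar q_i$. A \emph{down step}, from 2 to 1, has the additional factor $1/\bar q_i$. Up and down steps alternate along a line, and we pair each up step with the next down step. In a line for $U$ all of them are paired. In a line for $W$ the last up step is unpaired.

\emph{Step 2: power counting.} The graphs for an expression $F$ as in (ii) or (iii) are trees. Lines for $U$ or $W$ merge at product vertices, and the further edges carry bounded multipliers. For $\|F\|^2$ we join two such trees by a \emph{root edge} and contract all photons. Edges are oriented towards the root edge. A photon covers the edges on the tree path between its two ends, and it carries a factor at most $C/|k|$.

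We assign scales to photons and edges, rounding down to $b,2b,4b,\dots$. A photon has the scale $\lambda\approx|k|$. For an edge $i$, let $\omega_i$ be the largest scale of a covering photon, or $b$ if there is none. Let $\lambda_i\approx\min(\omega_i,\max(|q_i|,b))$. Then $|q_i|\le CN\lambda_i$ and $\Om_i\le CN\omega_i$, and for steps $\bar q_i\ge\max(\lambda_i,\sqrt{\omega_i})$.

With $P\ge1$ photons there are at most $\Ll^{CP}$ graphs and assignments of scales. This factor is compensated by $\tau^{2P}$. We therefore fix a graph and an assignment, and ignore factors $\Ll^{CP}$.

For $\kappa\in\{b,2b,\dots\}$, call a photon or an edge \emph{high} if $\lambda>\kappa$, and \emph{low} otherwise. Choose a spanning tree of the whole graph greedily, by decreasing $\lambda$. The momenta of the remaining photons and edges are coordinates with Jacobian one, and each contributes a volume $\lambda^3$. The number of high ones among them is the number of independent loops in the high subgraph. Without the additional factors of the up and down steps, the integral is thus bounded by
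\begin{equation}\label{pc}
\prod_\kappa2^{\deg(\kappa)},\qquad
\deg(\kappa)=3\,\#\text{high loops}-\#\text{high photons}-\#\text{high steps}.
\end{equation}
The powers of $b$ cancel, because there are $2P$ steps.

Deleting the low edges cuts the electron tree into \emph{segments}, which the high photons link into \emph{components}. Consider a component with $s$ segments, $P'$ high photons and $l$ ends of low photons. Let $s'\le s$ be the number of its photon vertices whose outgoing edge is low. Its contribution to $\deg(\kappa)$ is
\begin{equation}\label{deg}
3(P'-s+1)-P'-(2P'+l-s')=3-3s+s'-l .
\end{equation}
If $s\ge2$, this is at most $-1$, and we call the component \emph{split}. If $s=1$, it is at most $0$ unless $s'=1$ and $l=0$. In that case the segment would be an insertion, or an initial piece of a line followed by an uncovered edge. Neither occurs.

Now let the up step $i$ be paired with the down step $j$. Their additional factor is at most $CN\min(\omega_i/\lambda_i,\sqrt{\omega_i/\omega_j})$. It raises the exponent in \eqref{pc} by at most one, and only for
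\[
\max(\lambda_i,\omega_j)\le\kappa<\omega_i .
\]
For such $\kappa$, cut the line at the edges which no high photon covers. These edges are low, and they include $j$. No high photon leaves the piece containing $i$, so this piece is a union of components. The low edge $i$ is covered by a high photon, so one of these components is split. Different pairs give different pieces. Hence \emph{each loss caused by a pair is compensated by its own split component}.

\emph{Step 3: proof of (ii) and (iii).} In (ii) all up steps are paired, so $F\prec1$. Let $\lambda_0,\omega_0$ belong to the root edge. For $\lambda_0\le\kappa<\omega_0$, a high photon covering the root edge lies in a split component which was not used in Step 2. We gain the factor $\lambda_0/\omega_0$, which compensates the weight $\Om/(|q|+b)$.

In (iii) each of the two trees has one unpaired up step $i$. It loses one unit for $\lambda_i\le\kappa<\omega_i$. A high photon covering $i$ lies in a split component. This component was not used in Step 2, since no high photon leaves the pieces used there and none of them contains $i$.

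If $\kappa\ge\omega_0$, nothing high connects the two trees. The two components are then distinct, and both losses are compensated. If $\kappa<\omega_0$, at most one unit is lost. The total loss is $\omega_0/b$, and the weight $1/(\Om+b)$ reduces it to $1/b$. The argument is the same if the line for $U^*$ is absent.

\emph{Step 4: proof of \eqref{prop} and (i).} We use induction on the order, simultaneously for all $|\nu|\le K$. Apart from the counterterm, $S$ at a given order involves $\Gg$ only at lower orders.

We apply Step 2 to the graphs of $S(p,\Om)$. The external energy $\Om$ is now included in the maximum defining $\omega_i$. The last vertex is given a low outgoing edge without a factor, so \eqref{pc} acquires a factor $b$. Pairs cause no loss for $\kappa<\Om$, and for $\kappa\ge\Om$ they are compensated as before. Here and below, scales within a factor $CN^2$ of a threshold cost only a power of $N$. Let $\eta>0$ be a constant, which is as small as we wish if $C_2$ is large. We claim that
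\begin{equation}\label{Sb}
|S_{22}|_\tau,\ \ |\partial_{p,\nu,\Om}S_{21}|_\tau,\ \ |\partial_\Om S_{11}|_\tau\le\eta,\qquad
|\partial_{p,\nu}S_{11}|_\tau\le\frac\eta\Ll\,\frac{\Om+b}{|p|+b},
\end{equation}
where the derivatives are taken at fixed $E$.

In $S_{22}$ the first down step $j$ is unpaired and all other up and down steps are paired. A component can have degree $1$ only if it is the whole line, with all edges high. The factor $1/\lambda_j$ compensates this, and also the factor $b$.

A derivative inserts a marked vertex and one more edge, which removes the factor $b$. The marked vertex counts like the end of a low photon in \eqref{deg}. We resum only the insertions which do not contain it. Then again no component has positive degree. For $\partial_p$ and $\partial_\nu$ the marked vertex is block off-diagonal, like $\gamma_j$. For $\partial_\Om$ it is $\operatorname{diag}(1,0)$, which acts as a cost-free change of index from 1 to 2 followed by an off-diagonal vertex.

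In the derivatives of $S_{21}$ every up step is paired. In $\partial_\Om S_{11}$ the up steps before the mark are paired. We pair those after the mark with the \emph{preceding} down step and use the mirror image of the argument in Step 2. The two families of pieces lie on opposite sides of the mark.

In $\partial_{p,\nu}S_{11}$ one up step $i$ is unpaired. For $\kappa\ge\Om$ it is compensated as in Step 3. For $\kappa<|p|/(CN^2)$, momentum conservation forces the first and the last vertex into one component, which is split if $i$ is low. The remaining scales give the factor $(\Om+b)/(|p|+b)$. This proves \eqref{Sb}.

Inside the graphs, $E$ acts as a shift of $-\Om$. Differentiating \eqref{vac} therefore gives $|\partial_\nu E|_\tau\le C\eta$. Reversing all photon momenta shows that $S_{21}$ is odd, and $E$ even, under $(p,\nu)\to(-p,-\nu)$. Integrating \eqref{Sb} and using \eqref{vac}, we obtain
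\[
|S_{21}|_\tau\le C\eta(|p|+|\nu|),\qquad |S_{11}|_\tau\le C\eta\,\Om\quad(\Om\ge K).
\]
The first bound gives $c\prec|\nu|$. Moreover $|S(q,\Om)|_\tau\le C\eta\left(\begin{smallmatrix}\Om&\bar q\\\bar q&1\end{smallmatrix}\right)$. Since $\Om\le\bar q^2$, the series $\Gg=\sum_m(\mathbf t^{-1}S)^m\mathbf t^{-1}$ satisfies \eqref{prop} for small $\eta$. This closes the induction.
\end{proof}

\begin{lem}\label{gauss}
Let $M$ be large. Let $B$ be an event determined by the modes $|k|\ge K$, with $\mathbb P(B)\le e^{-2M}$, and let $h=(H_f+1)^{-1}1_B+e^{-2M}$. Then $e^{-2M}\le h\le2$, $\Ex h\le2e^{-2M}$, and $\nabla h$ is bounded. For $\phi\in\Hh^1$,
\begin{gather*}
\tag{a}\tfrac14\big\||\nabla\ln h|\phi\big\|^2+\tfrac12\|1_Bh^{-1/2}\phi\|^2\le\|\nabla\phi\|^2+\|\phi\|^2,\\
\tag{b}\|1_{h>e^{-M}}\phi\|^2\le\frac{16}{MK}\|\nabla\phi\|^2+\tfrac12\|\phi\|^2 .
\end{gather*}
\end{lem}

\begin{proof}
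The first statements hold because $e^{-tH_f}$ is a Markov semigroup and, by Mehler's formula, $|\nabla e^{-tH_f}1_B|\le Ct^{-1/2}$.

For (a), expand $\|\nabla\phi-\frac12\phi\nabla\ln h\|^2\ge0$ and integrate by parts. This gives
\[
\|\nabla\phi\|^2\ge\Big(\phi,\Big[\tfrac14|\nabla\ln h|^2+\frac{H_fh}{2h}\Big]\phi\Big),
\]
and $H_fh\ge1_B-h$.

For (b), write $\phi=\phi'+\phi''$, where $\phi'$ is the part with at most $M/8$ photons in $|k|\ge K$. Then $\|\phi''\|^2\le\frac8{MK}\|\nabla\phi\|^2$. Since $\mathbb P(h>e^{-M})\le2e^{-M}$, H\"older's inequality and \eqref{hyp} give
\[
\|1_{h>e^{-M}}\phi'\|\le(2e^{-M})^{1/4}3^{M/16}\|\phi\|\le\tfrac12\|\phi\| .\qedhere
\]
\end{proof}

\begin{thebibliography}{JKO}
\bibitem[A]{A} S.~Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.
\bibitem[BH]{BH} V.~Bach, A.~Hach, \emph{On the ultraviolet limit of the Pauli--Fierz Hamiltonian in the Lieb--Loss model}, arXiv:2004.06494.
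\bibitem[BV]{BV} J.-M.~Barbaroux, S.~Vugalter, \emph{Quantitative estimates on the binding energy for hydrogen in non-relativistic QED. II. The spin case}, arXiv:1306.4464.
\bibitem[CH]{CH} I.~Catto, C.~Hainzl, \emph{Self-energy of one electron in non-relativistic QED}, arXiv:math-ph/0207036.
\bibitem[F1]{F1} S.~Futakuchi, \emph{The sharp leading asymptotics of the self-energy of the spinless Pauli--Fierz model}, arXiv:2610.34122.
\bibitem[F2]{F2} S.~Futakuchi, \emph{The effective mass of the Pauli--Fierz electron: a cutoff-independent lower bound and the breakdown of mass renormalization}, arXiv:2610.34125.
\bibitem[H]{H} C.~Hainzl, \emph{One non-relativistic particle coupled to a photon field}, arXiv:math-ph/0202001.
\bibitem[HS]{HS} C.~Hainzl, R.~Seiringer, \emph{Mass renormalization and energy level shift in non-relativistic QED}, Adv. Theor. Math. Phys. \textbf{6} (2002), 847--871.
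\bibitem[Hi]{Hi} F.~Hiroshima, \emph{Self-adjointness of the Pauli--Fierz Hamiltonian for arbitrary values of coupling constants}, Ann. Henri Poincar\'e \textbf{3} (2002), 171--201.
\bibitem[HI]{HI} F.~Hiroshima, K.~R.~Ito, \emph{Mass renormalization in non-relativistic quantum electrodynamics with spin $1/2$}, Rev. Math. Phys. \textbf{19} (2007), 405--454.
\bibitem[HSp]{HSp} F.~Hiroshima, H.~Spohn, \emph{Mass renormalization in nonrelativistic quantum electrodynamics}, J. Math. Phys. \textbf{46} (2005), 042302.
\bibitem[J]{J} S.~Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.
\bibitem[JKO]{JKO} V.~V.~Jikov, S.~M.~Kozlov, O.~A.~Oleinik, \emph{Homogenization of differential operators and integral functionals}, Springer, 1994.
\bibitem[Le]{Le} J.-M.~L\'evy-Leblond, \emph{Nonrelativistic particles and wave equations}, Comm. Math. Phys. \textbf{6} (1967), 286--311.
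\bibitem[LL]{LL} E.~H.~Lieb, M.~Loss, \emph{Self-energy of electrons in non-perturbative QED}, arXiv:math-ph/9908020.
\bibitem[R]{R} V.~Rivasseau, \emph{From perturbative to constructive renormalization}, Princeton University Press, 1991.
\bibitem[W]{W} S.~Weinberg, \emph{High-energy behavior in quantum field theory}, Phys. Rev. \textbf{118} (1960), 838--849.
\end{thebibliography}

\end{document}
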